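\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Dispersive decay for long-range Hartree--Fock equations]{The Sharp Range of Dispersive Decay for Long-Range Hartree--Fock Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small solutions of the Hartree--Fock equation with the repulsive interaction $|x|^{-\theta}$, $0<\theta<1$. For particles of spin $1/2$ in three dimensions, we prove that the small-data dispersive estimate holds if and only if $\theta>1/2$. Above this threshold we obtain optimal decay and modified scattering for any rank, any spin and any dimension $d\ge2$. At $\theta=1/2$, arbitrarily small Gaussian data of rank two produce solutions whose density decays more slowly than $t^{-3}$ by a power of $t$. For $\theta<1/2$, the estimate fails however much regularity and localization is assumed. This is in contrast with the Hartree equation, whose small solutions decay at the free rate throughout the range. The obstruction is a conical eigenvalue crossing, created by the exchange term, which focuses the solution.
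\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hartree--Fock equations}
Let $d\ge2$, and let $q\ge1$ be the number of spin states. A density matrix is a nonnegative trace-class operator $\gamma$ on $L^2(\RR^d;\CC^q)$, so that its kernel takes values in the $q\times q$ matrices. We study
\begin{equation}\label{eq:HF}
 \ii\partial_t\gamma=\bigl[-\tfrac12\Delta+V*\rho_\gamma-\mathsf X_\gamma,\gamma\bigr],
 \qquad V(x)=|x|^{-\theta},\qquad 0<\theta<1,
\end{equation}
where $\rho_\gamma(x)=\tr\gamma(x,x)$ and $\mathsf X_\gamma$ has the kernel $V(x-x')\gamma(x,x')$. The case $q=1$ is the spinless model, and $q=2$ describes electrons.

Long-range scattering theory begins with the statement that small solutions spread as fast as free ones. Put
\[
\begin{aligned}
 \mathcal N_m(\gamma_0)&=\|\langle\nabla\rangle^m\gamma_0\langle\nabla\rangle^m\|_{\mathfrak S^1}
 +\|\langle x\rangle^m\gamma_0\langle x\rangle^m\|_{\mathfrak S^1},\\
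 \mathcal D(\gamma)&=\sup_{t}\,(1+t)^d\|\rho_\gamma(t)\|_{L^\infty},
\end{aligned}
\]
the supremum being taken over the forward lifespan. We ask for which $\theta$ there are $m$, $C$ and $\epsilon_*>0$ such that
\begin{equation}\label{eq:disp}
 \mathcal D(\gamma)\le C\,\mathcal N_m(\gamma(0))\qquad\text{whenever }\ \mathcal N_m(\gamma(0))\le\epsilon_* .
\end{equation}

\subsection{Previous results}
For the scalar Hartree equation, small-data decay and modified scattering were proved by Hayashi and Naumkin for $\theta=1$ \cite{HN98} and for $1/2<\theta<1$ \cite{HN01}; see also \cite{Nak}. Ginibre and Velo \cite{GV} constructed modified wave operators for all $0<\theta\le1$. Recently Huang and Xie \cite{HX} settled the forward problem for $0<\theta\le1/2$ in three dimensions. Small Hartree solutions thus decay at the free rate for every long-range exponent.

For finite-rank Hartree--Fock systems, Wada \cite{Wada} treated $\theta=1$, and Shimomura \cite{Shi} proved dispersive estimates in dimensions $d\ge3$ for potentials decaying more slowly than the Coulomb potential. Kawamoto, Lee, Yang and You \cite{KLYY} proved \eqref{eq:disp} and modified scattering for $\theta=1$ and infinite rank. For $0<\theta<1$ they excluded linear scattering for solutions of rank at least two with $\mathcal D(\gamma)<\infty$, and they asked for the construction of such solutions \cite[Remark~1.5]{KLYY}. These works concern $q=1$.

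Small solutions with slow decay are known for certain cubic Schr\"odinger systems on the line \cite{KMSU,MSU}. There the leading nonlinear dynamics already changes the amplitude. This cannot happen for \eqref{eq:HF}, whose resonant dynamics conserves the density at every velocity. In the linear theory, Yafaev \cite{Yaf} showed that completeness can fail for time-dependent external potentials. In our examples the potential is generated by the solution itself.

\subsection{Resonant dynamics and conical crossings}\label{sec:heur}
In the velocity variable $y=x/t$, a solution of size $\epsilon$ is described by a matrix-valued function $v$ satisfying
\begin{equation}\label{eq:v}
 \ii\partial_tv=-\frac1{2t^2}\Delta v+\epsilon t^{-\theta}\,vA[v],\qquad
 A[v]=V*\bigl(|v|^2I-v^*v\bigr);
\end{equation}
see Subsection~\ref{sec:half}. The free decay rate corresponds to a bound on $\|v(t)\|_\infty$. If the Laplacian is dropped, we obtain the resonant equation, which preserves $|v(t,y)|$. It also creates frequencies of size $\lambda(t)\approx\epsilon t^{1-\theta}$. The accumulated effect of the Laplacian is therefore of size $\int\lambda^2t^{-2}\,\dd t$, which is finite exactly when $\theta>1/2$.

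For the Hartree equation this divergence is harmless. The potential is a smooth scalar function, and the divergent terms can be placed in a phase. In \eqref{eq:v} the potential is a smooth matrix, but its eigenvalues need not be smooth. We shall consider solutions for which
\[
 A\approx aI+c\,y\cdot\sigma\qquad\text{near }y=0,
\]
where $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. The eigenvalues are then $a\pm c|y|$. The upper one is a conical well, as in a magnetic quadrupole trap \cite{Mig}, and it pulls part of the solution towards $y=0$. We prove that this focusing destroys \eqref{eq:disp} as soon as $\theta\le1/2$.

\subsection{Main results}
We begin above the threshold.

\begin{theorem}\label{thm:above}
Let $d\ge2$, $q\ge1$, $1/2<\theta<1$ and $m=\lfloor d/2\rfloor+1$. There are $\epsilon_*,\delta>0$ such that, if $\gamma_0\ge0$ and $\epsilon:=\mathcal N_m(\gamma_0)\le\epsilon_*$, the solution of \eqref{eq:HF} with $\gamma(0)=\gamma_0$ is global and
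\[
 \|\rho_\gamma(t)\|_{L^p}\lesssim\epsilon\langle t\rangle^{-d(1-1/p)},\qquad 1\le p\le\infty,\quad t\ge0 .
\]
Moreover, there is $\rho_\infty\in L^1\cap L^\infty$ such that
\[
 \|t^d\rho_\gamma(t-1,t\,\cdot)-\rho_\infty\|_{L^1\cap L^\infty}\lesssim\epsilon t^{-\delta},\qquad t\ge1 .
\]
\end{theorem}

Now let $d=3$ and $q=2$. Consider a Schwartz function with values in the $2\times2$ matrices, of the form
\[
 \kappa_0(x)=f(|x|)I+g(|x|)\,x\cdot\sigma .
\]
We call the density matrix $\gamma_*(x,x')=\kappa_0(x)\kappa_0(x')^*$ \emph{admissible} if
\begin{equation}\label{eq:adm}
 \widehat\kappa_0(0)\ne0,\qquad
 \int_{\RR^3}|\xi|^{-\theta-2}\tr\bigl[(\xi\cdot\sigma)\,\widehat\kappa_0(\xi)^*\widehat\kappa_0(\xi)\bigr]\dd\xi\ne0 .
\end{equation}
These conditions are open and dense among the functions of the above form. An example, for every $\theta$, is
\[
 \kappa_0(x)=\ee^{-|x|^2/2}(I+\ii\,x\cdot\sigma),\qquad
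 \widehat\kappa_0(\xi)=(2\pi)^{3/2}\ee^{-|\xi|^2/2}(I+\xi\cdot\sigma).
\]
Write $\gamma^\epsilon$ for the solution with $\gamma^\epsilon(0)=\epsilon\gamma_*$. The next two theorems are our main results.

\begin{theorem}[Anomalous decay at the threshold]\label{thm:at}
Let $d=3$, $q=2$ and $\theta=1/2$, and let $\gamma_*$ be admissible. There are $c,C>0$ such that, for every sufficiently small $\epsilon>0$, the solution $\gamma^\epsilon$ is global and
\[
 c\,\epsilon\,t^{-3+c\epsilon^4}\le\|\rho_{\gamma^\epsilon}(t)\|_{L^\infty}\le C\epsilon\,t^{-3+C\epsilon^2},\qquad t\ge\epsilon^{-4}.
\]
In particular, $\mathcal D(\gamma^\epsilon)=\infty$.
\end{theorem}

\begin{theorem}[Failure of the estimate below the threshold]\label{thm:below}
Let $d=3$, $q=2$ and $0<\theta<1/2$, and let $\gamma_*$ be admissible. Then
\[
 \lim_{\epsilon\to0}\epsilon^{-1}\mathcal D(\gamma^\epsilon)=\infty .
\]
\end{theorem}

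Since $\mathcal N_m(\epsilon\gamma_*)=C_m\epsilon$ for every $m$, and $\CC^2\subset\CC^q$ for $q\ge2$, the three theorems combine as follows.

\begin{corollary}
Let $d=3$, $q\ge2$ and $0<\theta<1$. Then \eqref{eq:disp} holds for some $m$, $C$ and $\epsilon_*$ if and only if $\theta>1/2$.
\end{corollary}

Particular solutions can still decay at the free rate below the threshold. The following result provides the solutions asked for in \cite[Remark~1.5]{KLYY} for every $\theta$ when $d=3$.

\begin{theorem}\label{thm:spinless}
Let $d=3$, $q=1$ and $0<\theta<1$. Let $f\ne0$ be a Schwartz function invariant under rotations about the $x_3$-axis, and let $\gamma_0=\epsilon\sum_{j=1}^2|x_jf\rangle\langle x_jf|$. For small $\epsilon>0$, the solution is global and $\mathcal D(\gamma)\lesssim\epsilon$.
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item An admissible $\gamma_*$ is a multiple of a rank-two projection, since $\int\kappa_0^*\kappa_0$ is a multiple of $I$. The symmetry $\gamma\mapsto L^{5-\theta}\gamma(L^2t,Lx,Lx')$ multiplies the trace by $L^{2-\theta}$. Theorem~\ref{thm:at} therefore also produces two-electron Slater determinants with anomalous decay.
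\item The data in Theorem~\ref{thm:above} are those of \cite[Theorem~1.1]{KLYY}, and their regularity does not depend on $\theta$. The decay estimate is an infinite-rank counterpart of \cite{Shi}, and we claim no novelty for the finite-rank cases covered there.
\item The upper bound in Theorem~\ref{thm:at} holds for every $q$ and all data with $\mathcal N_4(\gamma_0)\le\epsilon$; see Proposition~\ref{prop:apriori}.
\item Two questions are left open. Our counterexamples use spin, and we do not decide \eqref{eq:disp} for $q=1$ and $\theta\le1/2$. For $\theta<1/2$ we disprove \eqref{eq:disp}, but we do not show that $\mathcal D(\gamma)=\infty$ for an individual solution.
\end{enumerate}
\end{remark}

\subsection{Half-density formulation}\label{sec:half}
As in \cite{KLYY}, we factor the density matrix. Write
\[
 \gamma(t,x,x')=\epsilon\,\kappa(t,x)\kappa(t,x')^*,
\]
where $\kappa(t,x)$ is a Hilbert--Schmidt operator from an auxiliary Hilbert space $\mathcal H$ to $\CC^q$. Its Hilbert--Schmidt norm is denoted by $|\kappa|$. In general we take $\kappa(0)=\sqrt{\gamma_0/\epsilon}$, and for admissible data we take $\mathcal H=\CC^2$. Then $\rho_\gamma=\epsilon|\kappa|^2$ and $\mathsf X_\gamma\kappa=\epsilon\kappa\,(V*\kappa^*\kappa)$. Hence \eqref{eq:HF} follows from
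\[
 \ii\partial_t\kappa=-\tfrac12\Delta\kappa+\epsilon\,\kappa A[\kappa],\qquad \kappa(0)=\kappa_0,
\]
with $A$ as in \eqref{eq:v}. For $t\ge1$, define $v$ by
\[
 \kappa(t-1,x)=t^{-d/2}\ee^{\ii|x|^2/(2t)}v(t,x/t).
\]
Then $v$ solves \eqref{eq:v} with $v(1)=v_1:=\ee^{-\ii|y|^2/2}\kappa_0$, and
\begin{equation}\label{eq:rho}
 t^d\rho_\gamma(t-1,ty)=\epsilon\,|v(t,y)|^2 .
\end{equation}
We have $\|v_1\|_{H^m}^2\lesssim\mathcal N_m(\gamma_0)/\epsilon$. After multiplying $\epsilon$ by a fixed constant, we may therefore assume $\|v_1\|_{H^m}\le1$.

Let $\mathcal U(t,y)$ be the unitary operator on $\mathcal H$ defined by
\[
 \ii\partial_t\,\mathcal U=\epsilon t^{-\theta}\,\mathcal U A[v(t)](y),\qquad\mathcal U(1,y)=I .
\]
Theorem~\ref{thm:above} will be deduced from the following modified scattering statement. Note that the modifier $\mathcal U$ is generated by the solution itself. We do not replace it by an exact resonant flow, as \cite{KLYY} does for $\theta=1$.

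\begin{theorem}\label{thm:above-v}
Let $d,q,\theta,m$ be as in Theorem~\ref{thm:above}, and let $\|v_1\|_{H^m}\le1$. For small $\epsilon$, the solution of \eqref{eq:v} is global, and there is $\omega$ with $\|\omega\|_{L^2\cap L^\infty}\lesssim1$ such that
\[
 \|v(t)-\omega\,\mathcal U(t)\|_{L^2\cap L^\infty}\lesssim t^{-\delta},\qquad t\ge1 .
\]
\end{theorem}

\subsection{Strategy of proof}
Theorems~\ref{thm:above}--\ref{thm:below} rest on one frequency estimate, Proposition~\ref{prop:conf}. It says that the part of $v$ at frequencies above a fixed multiple of the accumulated force $\epsilon\int t^{-\theta}\|\nabla A\|_\infty\,\dd t$ is as small as the corresponding tail of the initial datum. No power of $t$ is lost. For $\theta>1/2$ this gives Theorem~\ref{thm:above-v} quickly. For $\theta=1/2$ it controls all small solutions for all time.

For admissible data, symmetry fixes the crossing at $y=0$ and makes its slope converge, while $v(t,0)$ need not vanish. This is where spin is used. We test $v$ against a solution of the dual of the linear equation with potential $y\cdot\sigma$. On the Fourier side the dual equation is scalar and involves a Dunkl operator.

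At $\theta=1/2$ the dual equation is scale invariant. It has a self-similar solution whose exponent has real part $6F^2+O(F^3)$, where $F=\lambda^2/t$ is a constant of size $\epsilon^2$. This gives the lower bound in Theorem~\ref{thm:at}.

For $\theta<1/2$ the quantity $\lambda^2/t$ grows, and perturbation theory is not available. The amplification at the origin is instead the value $G(-\ii F)$ of an entire function with nonnegative Taylor coefficients. Positivity lets us estimate $G$ on the real axis. The Phragm\'en--Lindel\"of theorem then shows that $G$ is unbounded on the imaginary axis.

\subsection{Notation}
We use $\widehat f(\xi)=\int\ee^{-\ii y\cdot\xi}f(y)\,\dd y$ and $\|f\|_{H^m}=\|\langle\nabla\rangle^mf\|_2$. The potential $A=A[v]$ is measured in the operator norm. Let $Q_R=[-R,R]^d$, and let $\Pi_{>R}$ be the sharp Fourier projection onto the complement of $Q_R$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $Q_1$ and supported in $Q_2$. The multiplier with symbol $\chi(\xi/R)$ is $P_R$. We write $X=L^2\cap L^\infty$. Constants never depend on $\epsilon$ or $t$.

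\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the potential estimates and the local theory. The frequency estimate is proved in Section~\ref{sec:freq}, and the case $\theta>1/2$ is treated in Section~\ref{sec:above}. Section~\ref{sec:dual} studies the dual equation. Theorems~\ref{thm:at} and~\ref{thm:below} are proved in Section~\ref{sec:fail}, and Theorem~\ref{thm:spinless} in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some lemmas}
\begin{lemma}\label{lem:pot}
Let $\|v\|_2\le1$, $A=A[v]$ and $\Theta=\bigl\||y|^{-\theta-1}*|v|^2\bigr\|_\infty$. Then
\[
 \|\nabla A\|_\infty\lesssim\Theta\lesssim(1+\|v\|_\infty)^2,\qquad
 \|(1-P_B)V\|_1\lesssim B^{\theta-d},
\]
and $\|(1-P_B)A\|_\infty\lesssim B^{\theta-d}\|v\|_\infty^2$ for $B>0$. If $d=3$, then also $\|\nabla^2A\|_\infty\lesssim(1+\|v\|_\infty)^2$.
\end{lemma}

\begin{proof}
The operator $|v|^2I-v^*v$ has norm at most $|v|^2$. Since $\theta<1$, the kernel $|y|^{-\theta-1}$ lies in $L^1+L^\infty$, and so does $|y|^{-\theta-2}$ if $d=3$. The function $(1-P_1)V$ is locally integrable. It decays rapidly, because its Fourier transform is a smooth symbol. Hence it lies in $L^1$, and scaling gives the bound for general $B$.
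\end{proof}

\begin{lemma}\label{lem:tail}
Suppose that $\|\Pi_{>R}f\|_2\lesssim R^{-m}$ for all $R\ge R_1\ge1$. If $0\le k<m-d/2$, then
\begin{equation}\label{eq:tail}
 \int_{\xi\notin Q_R}|\xi|^k|\widehat f|\,\dd\xi\lesssim R^{k+d/2-m},\qquad R\ge R_1 .
\end{equation}
If $d=3$ and $m=4$, then $\|\nabla^kf\|_p\lesssim R_1^k(1+\|f\|_p)$ for $k\le2$ and $p\in\{2,\infty\}$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz on dyadic shells to get \eqref{eq:tail}. For the last claim, use Bernstein's inequality for $P_{R_1}f$ and the tail bounds for $(1-P_{R_1})f$.
\end{proof}

We also record that a solution of \eqref{eq:v} satisfies
\begin{equation}\label{eq:cont}
 \partial_t(v^*v)=\frac{\ii}{2t^2}\nabla\cdot(v^*\nabla v-\nabla v^*\,v)-\ii\epsilon t^{-\theta}[v^*v,A],
 \qquad |\partial_t|v||\le\frac{|\Delta v|}{2t^2}.
\end{equation}

\subsection{Local well-posedness}
\begin{lemma}\label{lem:LWP}
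Let $k>d/2$ be an integer and $v_1\in H^k$. Then \eqref{eq:v} has a unique maximal solution $v\in C([1,T_*);H^k)$, and $\|v(t)\|_2$ is constant. If $T_*<\infty$, then $\|v(t)\|_\infty$ is unbounded on $[1,T_*)$.
\end{lemma}

\begin{proof}
Since $V\in L^1+L^\infty$, the Leibniz rule and the Gagliardo--Nirenberg inequalities show that the nonlinearity is a bounded trilinear map on $H^k$ and that
\[
 \|vA[v]\|_{H^k}\lesssim\|v\|_X^2\|v\|_{H^k}.
\]
These are the estimates of \cite[Lemmas~2.3--2.5]{KLYY}, whose proofs use only this property of $V$ and apply to $\CC^q$-valued orbitals. The contraction principle and Gr\"onwall's inequality now apply. The $L^2$ norm is conserved because $A$ is self-adjoint.
\end{proof}

The same argument applies to $\kappa$ in $H^m\cap\langle x\rangle^{-m}L^2$, with the same continuation criterion. By ``the solution'' of \eqref{eq:HF} we mean $\gamma=\epsilon\kappa\kappa^*$. It is unique among nonnegative solutions with $\langle\nabla\rangle^m\gamma\langle\nabla\rangle^m\in C_t\mathfrak S^1$, by the argument of \cite[Subsection~6.2]{KLYY}.

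\section{Frequency estimates}\label{sec:freq}

\begin{proposition}\label{prop:conf}
Let $0<\theta<1$, and let $m>d/2$ be an integer. There are $\delta_0,K,C>0$, depending only on $d,\theta,m$, with the following property. Let $v$ solve \eqref{eq:v} on $[1,T]$ with $\|v_1\|_{H^m}\le1$, and let $N\ge1$ satisfy
\begin{equation}\label{eq:hyp}
 \epsilon\int_1^Tt^{-\theta}\|\nabla A\|_\infty\,\dd t\le N,\qquad
 \epsilon\int_1^Tt^{-\theta}\|v\|_\infty^2\,\dd t\le N^{1+\delta_0}.
\end{equation}
Then $\|\Pi_{>R}v(t)\|_2\le CR^{-m}$ for all $R\ge KN$ and $1\le t\le T$.
\end{proposition}

\begin{proof}
Since $d-\theta>1$, we can choose $\delta_0\in(0,1)$ with $(1-\delta_0)(d-\theta)\ge1+2\delta_0$. Put
\[
 B=N^{1-\delta_0},\qquad A^\lo=P_BA,\qquad A^\hi=A-A^\lo .
\]
Let $U(t,s)$ be the unitary propagator of the linear equation
\[
 \ii\partial_tf=-\tfrac12t^{-2}\Delta f+\epsilon t^{-\theta}fA^\lo .
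\]

\emph{Step 1: finite speed in frequency.} We use exponential weights in the manner of Combes and Thomas \cite{CT}. Let $E$ be one of the $2d$ multipliers $\ee^{\pm\xi_j/B}$. It acts by a complex translation, so $E(fA^\lo)=(Ef)(EA^\lo)$. The spectrum of $A^\lo$ lies in $Q_{2B}$. Taylor's formula and Bernstein's inequality give
\[
 \|EA^\lo-A^\lo\|_\infty\le\sum_{n\ge1}\frac{(2B)^{n-1}}{n!\,B^n}\|\partial_jA^\lo\|_\infty\le C_0B^{-1}\|\nabla A\|_\infty .
\]
If $f,Ef\in L^2$, the Dyson series shows that $EU(t,s)f$ solves the linear equation with the potential $EA^\lo$. As $A^\lo$ is self-adjoint, the energy estimate and \eqref{eq:hyp} yield
\[
 \|EU(t,s)f\|_2\le\ee^{C_0N/B}\|Ef\|_2 .
\]
If $\widehat f$ is supported in $Q_R$, then $\|Ef\|_2\le\ee^{R/B}\|f\|_2$. With $K_0=C_0+1$, we conclude that every $f\in L^2$ satisfies
\begin{equation}\label{eq:speed}
 \|\Pi_{>R+K_0N}U(t,s)f\|_2\le\|\Pi_{>R}f\|_2+2d\,\ee^{-N^{\delta_0}}\|f\|_2 .
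\end{equation}

\emph{Step 2: the rough part of the potential.} Let $e(R)=\sup_{t\le T}\|\Pi_{>R}v(t)\|_2$. The term $vA^\hi$ is trilinear in $v$, with the convolution kernel $(1-P_B)V$. By Lemma~\ref{lem:pot}, its $L^2$ norm is at most $CB^{\theta-d}$ times the $L^2$ norm of any one factor and the $L^\infty$ norms of the other two. If all three factors are replaced by $P_Rv$, its spectrum lies in $Q_{6R}$. Therefore
\[
 \|vA^\hi\|_2\lesssim B^{\theta-d}\|v\|_\infty^2,\qquad
 \|\Pi_{>6R}(vA^\hi)\|_2\lesssim B^{\theta-d}\|v\|_\infty^2\,e(R).
\]
By \eqref{eq:hyp} and the choice of $\delta_0$, we have $\epsilon B^{\theta-d}\int_1^Tt^{-\theta}\|v\|_\infty^2\,\dd t\le N^{-\delta_0}$. We apply \eqref{eq:speed} to Duhamel's formula
\[
 v(t)=U(t,1)v_1-\ii\epsilon\int_1^ts^{-\theta}U(t,s)(vA^\hi)(s)\,\dd s .
\]
For $R\ge N$, this gives
\[
 e\bigl((6+K_0)R\bigr)\le CN^{-m}+CN^{-\delta_0}e(R).
\]
Start from $e(N)\le1$ and iterate $n=\lceil m/\delta_0\rceil$ times. We obtain $e(KN)\le CN^{-m}$ with $K=(6+K_0)^n$. Since \eqref{eq:hyp} remains true when $N$ is increased, we may replace $N$ by $R/K$.
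\end{proof}

\section{Modified scattering above the threshold}\label{sec:above}

\subsection{Proof of Theorem~\ref{thm:above-v}}
\begin{proof}
Suppose that $\|v(t)\|_\infty\le M$ on $[1,T]$, and take $\epsilon$ small in terms of $M$. The constants below do not depend on $M$. By Lemma~\ref{lem:pot}, \eqref{eq:hyp} holds on $[1,t]$ with $N=t^{1-\theta}$. Put $R=8Kt^{1-\theta}$ and $\eta=m-d/2$, and split
\[
 v=v'+v'',\qquad v'=P_{R/8}v .
\]
Proposition~\ref{prop:conf} and \eqref{eq:tail} give $\|v''\|_X\lesssim R^{-\eta}$.

The function $w=P_Rv$ satisfies $\ii\partial_tw=\epsilon t^{-\theta}wA+\mathcal E$, where
\[
 \mathcal E=-\frac{\Delta w}{2t^2}+\ii(\partial_tP_R)v''+\epsilon t^{-\theta}\bigl(P_R(vA)-(P_Rv)A\bigr).
\]
The first term is $O(t^{-2\theta}\|w\|_X)$ in $X$ by Bernstein's inequality, and the second is $O(t^{-1}R^{-\eta})$. For the commutator, the kernel of $P_R$ gives
\[
 \|P_R(v''A)-(P_Rv'')A\|_X\lesssim R^{-1}\|\nabla A\|_\infty\|v''\|_X .
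\]
The spectrum of $v'P_{R/4}A$ lies in $Q_R$, so
\[
 P_R(v'A)-(P_Rv')A=-(1-P_R)\bigl(v'(1-P_{R/4})A\bigr).
\]
By Lemma~\ref{lem:pot}, this is $O(R^{\theta-d}(1+M)^3)$ in $X$. Since $t^{-\theta}\approx R/t$, we arrive at
\[
 \|\mathcal E\|_X\lesssim t^{-2\theta}\|w\|_X+t^{-1}\bigl(R^{-\eta}+R^{1+\theta-d}\bigr)\lesssim t^{-1-\delta}(1+\|w\|_X),
\]
where $\delta=\min\{2\theta-1,\ (1-\theta)\eta,\ (1-\theta)(d-1-\theta)\}>0$.

Now $\ii\partial_t(w\,\mathcal U^*)=\mathcal E\,\mathcal U^*$, and $\mathcal U$ is unitary at each $y$. Gr\"onwall's inequality bounds $\|w\|_X$. Since $\|v-w\|_X\lesssim R^{-\eta}$, we get $\|v\|_X\le C_1$. With $M=2C_1$, a continuity argument and Lemma~\ref{lem:LWP} show that $v$ is global and that these bounds hold for all $t$. Consequently $w\,\mathcal U^*$ converges in $X$ to a limit $\omega$ at the rate $t^{-\delta}$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:above}}
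\begin{proof}
The decay estimate follows from \eqref{eq:rho} and the bound on $\|v\|_X$. Put $\rho_\infty=\epsilon|\omega|^2$. Since $|\omega\,\mathcal U|=|\omega|$, we have
\[
 \bigl||v|^2-|\omega|^2\bigr|\le(|v|+|\omega|)\,|v-\omega\,\mathcal U|,
\]
which gives the convergence of the density.
\end{proof}

\section{The dual equation}\label{sec:dual}

For a holomorphic function $\ell$ of one variable, define the Dunkl operator \cite{Dunkl}
\[
 D\ell(\zeta)=\ell'(\zeta)+\frac{\ell(\zeta)-\ell(-\zeta)}\zeta .
\]
Thus $D\zeta^n=[n]\zeta^{n-1}$, where $[n]=n$ for even $n$ and $[n]=n+2$ for odd $n$. It enters through the identity
\begin{equation}\label{eq:dirac}
 \sum_{j=1}^3\sigma_j\,\partial_{\xi_j}\bigl(\ell(\xi\cdot\sigma)\bigr)=(D\ell)(\xi\cdot\sigma),\qquad\xi\in\RR^3 .
\end{equation}
This is checked on monomials, using $(\xi\cdot\sigma)^2=|\xi|^2I$ and $\sum_j\sigma_j^2=3I$.

\subsection{A self-similar solution}
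\begin{lemma}\label{lem:eig}
Let $r\ge6$. For small $z\in\CC$, there are $\alpha(z)\in\CC$ and a holomorphic function $\ell_z$ on $\{|\zeta|<r\}$ such that
\begin{equation}\label{eq:eig}
 (\alpha+\zeta\partial_\zeta+D)\ell_z=z\zeta^2\ell_z ,
\end{equation}
and
\[
 \sup_{|\zeta|<r}|\ell_z-1|\lesssim|z|,\qquad \alpha(z)=3z-6z^2+O(|z|^3).
\]
\end{lemma}

\begin{proof}
Work in the Banach algebra of power series $h=\sum h_n\zeta^n$ with the norm $\sum|h_n|r^n$. Define $J1=0$ and $J\zeta^n=\zeta^n/n$ for $n\ge1$. With $\ell=1+Jh$ and $\alpha=h_0$, equation \eqref{eq:eig} becomes
\[
 (1+DJ)h+h_0Jh=z\zeta^2(1+Jh).
\]
Since $\|DJ\|\le3/r\le1/2$, the implicit function theorem gives a holomorphic family of solutions $h(z)$ with $h(0)=0$.

Expand $\ell_z=1+z\ell^{(1)}+z^2\ell^{(2)}+\cdots$ and $\alpha=\alpha_1z+\alpha_2z^2+\cdots$. The coefficients are uniquely determined by $\ell^{(j)}(0)=0$ and
\[
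 (\zeta\partial_\zeta+D)\ell^{(1)}+\alpha_1=\zeta^2,\qquad
 (\zeta\partial_\zeta+D)\ell^{(2)}+\alpha_2=(\zeta^2-\alpha_1)\ell^{(1)} .
\]
Substitution verifies that
\[
 \ell^{(1)}=\tfrac12\zeta^2-\zeta,\quad\alpha_1=3,\qquad
 \ell^{(2)}=\tfrac18\zeta^4-\tfrac12\zeta^3+\tfrac12\zeta^2+2\zeta,\quad\alpha_2=-6 .\qedhere
\]
\end{proof}

\subsection{The amplification factor}
Let $1<\beta<2$ and $\mu(\tau)=\tau^{-1-\beta}$. For $z\in\CC$, consider the backward problem
\begin{equation}\label{eq:L}
 -\partial_\tau L=DL+z\mu(\tau)\zeta^2L,\qquad0<\tau\le1,\qquad L(1,\zeta)=1 .
\end{equation}

\begin{lemma}\label{lem:G}
Problem \eqref{eq:L} has a solution that is entire in $(\zeta,z)$, and there is an entire function $G$ such that
\[
 L(\tau,\tau\zeta)\longrightarrow G(z)\qquad\text{as }\tau\to0,
\]
locally uniformly in $(\zeta,z)$. Moreover, $\sup_{F>0}|G(-\ii F)|=\infty$.
\end{lemma}

\begin{proof}
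\emph{Step 1: construction.} Put $L=\sum_kz^kL_k$, where $L_0=1$ and
\[
 L_k(\tau)=\int_\tau^1\mu(s)\,\ee^{(s-\tau)D}\bigl(\zeta^2L_{k-1}(s)\bigr)\dd s .
\]
Each $L_k$ is a polynomial in $\zeta$ with nonnegative coefficients. Since $[n]\le3n$, replacing $D$ by $3\partial_\zeta$ increases all coefficients. The resulting equation is solved by characteristics, so the series converges and
\[
 |L(\tau,\zeta)|\le\exp\Bigl(|z|\int_\tau^1\mu(s)\bigl(|\zeta|+3(s-\tau)\bigr)^2\dd s\Bigr).
\]
In particular, $|L|\le\ee^{C|z|}$ for $|\zeta|\le\tau^{\beta/2}$. Cauchy's estimate gives $|\partial_\zeta L|\le2\tau^{-\beta/2}\ee^{C|z|}$ on the disc of half this radius. Now $-\partial_\tau L(\tau,0)=3\partial_\zeta L(\tau,0)$ and $\beta/2<1$. Hence $L(\tau,0)$ has a limit $G(z)$, and $L(\tau,\tau\zeta)-L(\tau,0)\to0$. The Taylor coefficients of $G$ are nonnegative.

\emph{Step 2: exponential type.} Put $\mathsf a=\int_0^1\mu(\tau)\tau^2\,\dd\tau=1/(2-\beta)$. For $z,\zeta>0$, positivity of the coefficients implies
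\[
 DL\le3\partial_\zeta L,\qquad DL\le\partial_\zeta L+2L/\zeta .
\]
Fix $\tau_0\in(0,1)$ and let $\zeta(\tau)=\tau+2\min(\tau,\tau_0)$. Using the first inequality for $\tau<\tau_0$ and the second for $\tau>\tau_0$, we find
\[
 -\frac{\dd}{\dd\tau}\log L(\tau,\zeta(\tau))\le z\mu(\tau)\zeta(\tau)^2+\frac2\tau\mathbf 1_{\tau>\tau_0}.
\]
Thus $G(z)\le\tau_0^{-2}\exp\bigl(z\int_0^1\mu(\tau)\zeta(\tau)^2\dd\tau\bigr)$. The integral tends to $\mathsf a$ as $\tau_0\to0$, by dominated convergence. Since $|G(z)|\le G(|z|)$ on $\CC$, the function $G$ has exponential type at most $\mathsf a$.

\emph{Step 3: a lower bound on the real axis.} Let $z>0$. Write $L=\sum l_n(\tau)\zeta^n$ and set
\[
 \Psi(\tau,p)=\sum_{n\ge0}\frac{[1][2]\cdots[n]}{n!}\,l_n(\tau)\,p^n,\qquad p\ge0 .
\]
Then $L(\tau,p)\le\Psi(\tau,p)\le L(\tau,3p)$, so $\Psi(\tau,\tau)\to G(z)$ as $\tau\to0$. From \eqref{eq:L} we get
\[
 -\partial_\tau\Psi=\partial_p\Psi+z\mu\,\mathcal K\Psi,\qquad
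 \mathcal Kp^n=\frac{[n+1][n+2]}{(n+1)(n+2)}\,p^{n+2}.
\]
One of $n+1$ and $n+2$ is odd, so the last fraction is at least $1+2/(n+2)$. Therefore
\begin{equation}\label{eq:K}
 \mathcal K\Psi(\tau,p)\ge p^2\Psi(\tau,p)+2\int_0^pp'\,\Psi(\tau,p')\,\dd p' .
\end{equation}
Dropping the integral and integrating along characteristics gives
\[
 \Psi(\tau,p)\ge\ee^{zS(\tau,p)},\qquad S(\tau,p)=\int_\tau^1\mu(s)(p+s-\tau)^2\dd s .
\]
For $0\le p\le\tau$, we have $S(\tau,\tau)-S(\tau,p)\le C\tau^{1-\beta}(\tau-p)$. We insert these bounds into the integral in \eqref{eq:K} and obtain
\[
 -\frac{\dd}{\dd\tau}\Bigl(\Psi(\tau,\tau)\ee^{-zS(\tau,\tau)}\Bigr)\ge2z\mu(\tau)\int_0^\tau p\,\ee^{-Cz\tau^{1-\beta}(\tau-p)}\dd p .
\]
If $z\tau^{2-\beta}\ge2$, restrict the integral to $\tau-p\le\tau^{\beta-1}/z$, where $p\ge\tau/2$. The right-hand side is then at least $\ee^{-C}/\tau$. Since $S(\tau,\tau)\to\mathsf a$, integration over $(0,1)$ gives
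\begin{equation}\label{eq:Glow}
 G(z)\,\ee^{-\mathsf az}\ge\frac{\ee^{-C}}{2-\beta}\log\frac z2,\qquad z\ge2 .
\end{equation}

\emph{Step 4.} Suppose that $G(-\ii F)$ is bounded for $F>0$. As $G(\bar z)=\overline{G(z)}$, the function $G$ is then bounded on the imaginary axis. By the Phragm\'en--Lindel\"of theorem \cite[Theorem~6.2.4]{Boas}, an entire function of exponential type at most $\mathsf a$ that is bounded on this axis is $O(\ee^{\mathsf a|\re z|})$. This contradicts \eqref{eq:Glow}.
\end{proof}

\section{Failure of the free decay rate}\label{sec:fail}

In this section $d=3$, $0<\theta\le1/2$ and $\|v_1\|_{H^4}\le1$. We put
\[
 N(t)=1+\epsilon t^{1-\theta}.
\]

\subsection{A priori bounds at the threshold}
\begin{proposition}\label{prop:apriori}
Let $\theta=1/2$ and $q\ge1$. For small $\epsilon$, the solution of \eqref{eq:v} is global, and
\[
 \|v(t)\|_\infty\le Ct^{C\epsilon^2},\qquad \|\Pi_{>R}v(t)\|_2\le CR^{-4}\quad\text{for }R\ge CN(t).
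\]
\end{proposition}

\begin{proof}
Let $\Theta(t)$ be as in Lemma~\ref{lem:pot}. Suppose that $\|v(t)\|_\infty\le Mt^\epsilon$ and $\Theta(t)\le M$ on $[1,T]$, and take $\epsilon$ small in terms of $M$. The constants $C,C_0,C_1$ below do not depend on $M$. Put
\[
 N_M(t)=1+M_1\epsilon t^{1/2},\qquad M_1=4M^2+CM .
\]
The first condition in \eqref{eq:hyp} holds on $[1,t]$ with $N=N_M(t)$. The second one follows from $t^{2\epsilon}\le2N_M^{\delta_0}$. This inequality holds because $t^{2\epsilon}\le2$ for $t\le\epsilon^{-4}$, while $N_M\ge t^{1/4}$ for $t\ge\epsilon^{-4}$.

Proposition~\ref{prop:conf} now gives the tail bound for $R\ge KN_M$. By Lemma~\ref{lem:tail},
\[
 \|\nabla^kv\|_p\le CN_M^k(1+\|v\|_p),\qquad k\le2,\quad p\in\{2,\infty\}.
\]
We have $\int_1^ts^{-2}N_M^2\,\dd s\le2+2M_1^2\epsilon^2\log t$. The second part of \eqref{eq:cont} and Gr\"onwall's inequality therefore imply
\[
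 1+\|v(t)\|_\infty\le C_0\,t^{CM_1^2\epsilon^2}\le C_0\,t^\epsilon .
\]
Next take the trace in the first part of \eqref{eq:cont}, which removes the commutator. Since $|y|^{-5/2}\in L^1+L^\infty$ and $N_M\le2t^{1/2}$, we obtain
\[
 \bigl\|\partial_t\bigl(|y|^{-3/2}*|v|^2\bigr)\bigr\|_\infty\le Ct^{-2}\bigl\||y|^{-5/2}*(|v||\nabla v|)\bigr\|_\infty\le Ct^{-3/2+2\epsilon}.
\]
Hence $\Theta(t)\le C_1$. The choice $M=2\max(C_0,C_1)$ closes the bootstrap, and Lemma~\ref{lem:LWP} gives global existence.
\end{proof}

\subsection{Expansion at the crossing}
From now on $q=2$ and the datum is admissible. Let $R_u$ be the rotation associated with $u\in SU(2)$. The relation $v(t,R_uy)=u\,v(t,y)u^{-1}$ holds at $t=1$, and it persists by uniqueness. The potential $A$ satisfies the same relation. Thus $v(t,y)$ and $A(t,y)$ are linear combinations of $I$ and $y\cdot\sigma$. In particular $[v^*v,A]=0$, the matrix $v(t,0)$ is a multiple of $I$, and
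\begin{equation}\label{eq:taylor}
 A(t,y)=a(t)I+c(t)\,y\cdot\sigma+O(|y|^2\|\nabla^2A\|_\infty)
\end{equation}
with real $a$ and $c$. Computing $\sum_j\tr(\sigma_j\partial_jA(t,0))$, we find
\begin{equation}\label{eq:c}
 c(t)=-\frac\theta6\int|y|^{-\theta-2}\tr\bigl[(y\cdot\sigma)\,v^*v\bigr]\dd y .
\end{equation}

When $\epsilon=0$, the solution $v(t)=\ee^{\ii(1-1/t)\Delta/2}v_1$ converges to
\[
 v_*=\ee^{\ii\Delta/2}v_1=(2\pi\ii)^{-3/2}\ee^{\ii|y|^2/2}\,\widehat\kappa_0 .
\]
Let $c_*$ be the value of \eqref{eq:c} at $v_*$. Condition \eqref{eq:adm} says that $v_*(0)\ne0$ and $c_*\ne0$. Replacing $\kappa_0(x)$ by $\kappa_0(-x)$ if necessary, we assume $c_*>0$.

In this subsection we consider global solutions, for a set of values of $\epsilon$ accumulating at zero, which satisfy
\begin{equation}\label{eq:P}
 \|v(t)\|_\infty\lesssim t^\nu,\qquad\|\Pi_{>R}v(t)\|_2\lesssim R^{-4}\quad\text{for }R\ge K'N(t).
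\end{equation}
Here $K'\ge1$ is a constant, $\nu=\epsilon$ if $\theta=1/2$, and $\nu=0$ if $\theta<1/2$. The symbol $o(1)$ refers to $\epsilon\to0$.

\begin{lemma}\label{lem:early}
Assume \eqref{eq:P}. Then $c(t)$ has a limit $c_\infty=c_*+o(1)$ as $t\to\infty$, and
\begin{equation}\label{eq:cinf}
 |c(t)-c_\infty|\lesssim t^{2\nu-1}N(t).
\end{equation}
Moreover, for $t\ge\epsilon^{-1/2}$,
\begin{equation}\label{eq:v0}
 \bigl||v(t,0)|-|v_*(0)|\bigr|\le o(1)+C\epsilon^2\int_1^ts^{\nu-2\theta}\dd s .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tail}, $\|\nabla^kv\|_X\lesssim t^\nu N^k$ for $k\le2$. Differentiate \eqref{eq:c} using \eqref{eq:cont}, in which the commutator vanishes. Integration by parts gives
\[
 |\dot c|\lesssim t^{-2}\int|y|^{-\theta-2}|v||\nabla v|\,\dd y\lesssim t^{2\nu-2}N ,
\]
and \eqref{eq:cinf} follows.

Let $t_1=\epsilon^{-1/2}$. Since $\epsilon\int_1^{t_1}t^{-\theta}\dd t\le\epsilon^{1/2}$, Duhamel's formula and the cubic estimate in $H^4$ show that $\|v(t_1)-v_*\|_{H^4}=o(1)$. Hence $c(t_1)=c_*+o(1)$, and \eqref{eq:cinf} gives $c_\infty=c_*+o(1)$. Finally, integrate $|\partial_t|v(t,0)||\lesssim t^{\nu-2}N^2$ from $t_1$ to obtain \eqref{eq:v0}.
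\end{proof}

Define
\[
 \lambda(t)=\frac{\epsilon c_\infty}{1-\theta}\,t^{1-\theta},\qquad\varphi(t)=\epsilon\int_1^ts^{-\theta}a(s)\,\dd s .
\]
We consider only times at which $\lambda\ge1$, so that $N\lesssim\lambda$. Fix $R_0\ge2$, independent of $\epsilon$, with $R_0\lambda\ge2K'N$ at all such times. By \eqref{eq:tail},
\begin{equation}\label{eq:out}
 \int_{|\xi|\ge R_0\lambda}|\widehat v(t,\xi)|\,\dd\xi\lesssim\lambda^{-5/2}.
\end{equation}
Let $\psi$ be a smooth radial cutoff, equal to $1$ for $|\xi|\le R_0$ and supported in $|\xi|\le2R_0$. For a bounded holomorphic function $\ell$ on $\{|\zeta|<3R_0\}$, with supremum norm $\|\ell\|$, set
\[
 \Lambda_t[\ell]=\frac{\ee^{\ii\varphi(t)}}{\sqrt2\,(2\pi)^3}\int\psi\Bigl(\frac\xi\lambda\Bigr)\tr\Bigl[\ell\Bigl(\frac{\xi\cdot\sigma}\lambda\Bigr)\widehat v(t,\xi)\Bigr]\dd\xi .
\]
The matrix $\psi(\xi)\ell(\xi\cdot\sigma)$ is smooth, with derivatives of each order bounded by $C\|\ell\|$. In physical space, $\Lambda_t[\ell]$ is therefore the pairing of $v$ with $\lambda^3k(\lambda y)$, where the Schwartz seminorms of $k$ are $O(\|\ell\|)$. Together with \eqref{eq:out}, this shows that
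\begin{equation}\label{eq:Lam}
 |\Lambda_t[\ell]|\lesssim\|\ell\|\,\|v(t)\|_\infty,\qquad|\Lambda_t[1]|=|v(t,0)|+O(\lambda^{-5/2}).
\end{equation}

\begin{lemma}\label{lem:pair}
Assume \eqref{eq:P}, and let $\ell=\ell(t,\zeta)$ solve
\begin{equation}\label{eq:dual}
 \partial_t\ell=\frac{1-\theta}t\,(\zeta\partial_\zeta+D)\ell+\frac{\ii\lambda^2}{2t^2}\,\zeta^2\ell .
\end{equation}
Then
\[
 \Bigl|\frac{\dd}{\dd t}\Lambda_t[\ell(t)]\Bigr|\lesssim\|\ell(t)\|\;t^{3\nu-1}\Bigl(\frac1\lambda+\frac\lambda t\Bigr).
\]
\end{lemma}

\begin{proof}
Put $W=A-aI-c_\infty\,y\cdot\sigma$. By \eqref{eq:taylor}, Lemma~\ref{lem:pot} and \eqref{eq:cinf},
\[
 |W(t,y)|\lesssim t^{2\nu}\bigl(|y|^2+\lambda t^{-1}|y|\bigr).
\]
The function $w=\ee^{\ii\varphi}v$ satisfies, in the sense of distributions,
\[
 \partial_t\widehat w=-\frac{\ii|\xi|^2}{2t^2}\widehat w+\dot\lambda\sum_j(\partial_{\xi_j}\widehat w)\,\sigma_j-\ii\epsilon t^{-\theta}\widehat{wW}.
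\]
Insert this into the derivative of $\Lambda_t[\ell(t)]$. In the middle term, integrate by parts and use cyclicity of the trace and \eqref{eq:dirac}. The terms that contain neither $W$ nor a derivative of $\psi$ add up to
\[
 \Lambda_t\Bigl[\partial_t\ell-\frac{\dot\lambda}\lambda(\zeta\partial_\zeta+D)\ell-\frac{\ii\lambda^2}{2t^2}\zeta^2\ell\Bigr].
\]
This vanishes by \eqref{eq:dual}, since $\dot\lambda/\lambda=(1-\theta)/t$. The terms with a derivative of $\psi$ are $O(t^{-1}\lambda^{-5/2}\|\ell\|)$ by \eqref{eq:out}. Since $\epsilon t^{-\theta}\lesssim\lambda/t$, the term with $W$ is bounded by
\[
 \frac{C\lambda}t\,\|v\|_\infty\int\lambda^3|k(\lambda y)|\,|W(t,y)|\,\dd y\lesssim\|\ell\|\,\frac\lambda t\,t^{3\nu}\Bigl(\frac1{\lambda^2}+\frac1t\Bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:at}}
\begin{proof}
Proposition~\ref{prop:apriori} and \eqref{eq:rho} give global existence and the upper bound. The proposition also shows that \eqref{eq:P} holds.

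Since $\theta=1/2$, the quantity $F=\lambda^2/t=4c_\infty^2\epsilon^2$ is constant in time. Apply Lemma~\ref{lem:eig} with $r=3R_0$ and $z=-\ii F$. Then
\[
 \re\alpha=6F^2+O(F^3)=(96c_*^4+o(1))\,\epsilon^4>0 .
\]
Let $t_0=\epsilon^{-4}$. By \eqref{eq:eig}, the function
\[
 \ell(t,\zeta)=(t/t_0)^{-\alpha/2}\,\ell_z(\zeta)
\]
solves \eqref{eq:dual}. For $t\ge t_0$ we have $\|\ell(t)\|\le2$ and $t^{1/4}\lesssim\lambda\lesssim t^{1/2}$. Lemma~\ref{lem:pair} gives
\[
 \bigl|\Lambda_t[\ell(t)]-\Lambda_{t_0}[\ell_z]\bigr|\lesssim\int_{t_0}^\infty s^{-5/4+3\epsilon}\dd s=o(1),
\]
uniformly in $t\ge t_0$.

At time $t_0$ we have $t_0^\epsilon\le2$, and $\|\ell_z-1\|\lesssim\epsilon^2$. The last term in \eqref{eq:v0} is $O(\epsilon^2|\log\epsilon|)$. Hence \eqref{eq:Lam} and \eqref{eq:v0} give $|\Lambda_{t_0}[\ell_z]|=|v_*(0)|+o(1)$. For small $\epsilon$ and all $t\ge t_0$, it follows that
\[
 \tfrac12|v_*(0)|\le|\Lambda_t[\ell(t)]|\lesssim(t/t_0)^{-\re\alpha/2}\,\|v(t)\|_\infty .
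\]
Since $t_0^{\re\alpha}=1+o(1)$, we obtain $\|v(t)\|_\infty^2\gtrsim t^{\re\alpha}$. By \eqref{eq:rho}, this is the required lower bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:below}}
\begin{proof}
Suppose that the conclusion is false. By \eqref{eq:rho}, there are $M$ and a sequence $\epsilon\to0$ along which $\sup_t\|v(t)\|_\infty\le M$. These solutions are global by Lemma~\ref{lem:LWP}. By Lemma~\ref{lem:pot}, \eqref{eq:hyp} holds on $[1,t]$ with $N$ replaced by $C(1+M)^2N(t)$. Proposition~\ref{prop:conf} therefore gives \eqref{eq:P}.

Put $\beta=1/(1-\theta)\in(1,2)$. Fix $F>0$ and $\tau_0\in(0,1)$. The quantity $\lambda^2/t=\beta^2c_\infty^2\epsilon^2t^{1-2\theta}$ increases to infinity, so we may define $T$ by
\[
 \frac{\beta\,\lambda(T)^2}{2T}=F .
\]
Then $T\approx\epsilon^{-2/(1-2\theta)}$ and $\lambda(T)\approx T^{1/2}$, with constants depending on $F$. Let $\tau=\lambda(t)/\lambda(T)$, so that $t=\tau^\beta T$, and put $t_0=\tau_0^\beta T$. Let $L$ solve \eqref{eq:L} with $z=-\ii F$, and define
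\[
 \ell(t,\zeta)=L(\tau,-\tau\zeta),\qquad t_0\le t\le T .
\]
We have
\[
 \dot\tau=\frac{(1-\theta)\tau}t,\qquad D\ell=-\tau(DL)(\tau,-\tau\zeta),\qquad\frac{\beta\lambda^2}{2t}=F\tau^{2-\beta}.
\]
These identities turn \eqref{eq:L} into \eqref{eq:dual}. Also $\ell(T)=1$, and $\|\ell(t)\|$ is bounded independently of $\epsilon$. Lemma~\ref{lem:pair} yields
\[
 \bigl|\Lambda_T[1]-\Lambda_{t_0}[\ell(t_0)]\bigr|\le C(F,\tau_0)\,T^{-1/2}=o(1).
\]

By \eqref{eq:Lam}, $|\Lambda_T[1]|\le M+o(1)$. Since $\epsilon^2t_0^{1-2\theta}\lesssim F\tau_0^{2-\beta}$, \eqref{eq:Lam} and \eqref{eq:v0} give
\[
 |\Lambda_{t_0}[1]|\ge|v_*(0)|-CF\tau_0^{2-\beta}-o(1).
\]
Write $\ell(t_0)=G(z)+(\ell(t_0)-G(z))$ and let $\epsilon\to0$. We obtain
\[
 M\ge|G(z)|\bigl(|v_*(0)|-CF\tau_0^{2-\beta}\bigr)-C\sup_{|\zeta|<3R_0}|L(\tau_0,-\tau_0\zeta)-G(z)| ,
\]
where $C$ and $R_0$ do not depend on $F$ or $\tau_0$. Now let $\tau_0\to0$. By Lemma~\ref{lem:G},
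\[
 |G(-\ii F)|\,|v_*(0)|\le M\qquad\text{for every }F>0 .
\]
Since $v_*(0)\ne0$, this contradicts the last assertion of that lemma.
\end{proof}

\appendix
\section{Spinless solutions with optimal decay}\label{app}

For the data of Theorem~\ref{thm:spinless}, symmetry keeps the solution in one eigenspace of $A$, and the corresponding eigenvalue is as regular as $A$. The amplitude--phase method of Ginibre and Velo \cite{GV} then applies.

\begin{proof}[Proof of Theorem~\ref{thm:spinless}]
Take $\mathcal H=\CC^2$ and the row vector $\kappa_0=f(x)(x_1,x_2)$, normalized so that $\|v_1\|_{H^2}\le1$. The solution belongs to every $H^k$ during its lifespan. For $u\in O(2)$ acting on $y_\perp=(y_1,y_2)$, uniqueness gives
\[
 v(uy)=v(y)u^T,\qquad A(uy)=uA(y)u^T .
\]
Taking for $u$ the reflection that fixes $y$, we see that $v(y)$ is a multiple of $(y_1,y_2)$. Hence $A$ is real symmetric, and $vA=\phi v$ for a real function $\phi$. With $Z=y_1+\ii y_2$ and $s=|Z|^2$, there is a smooth real function $b(s,y_3)$ such that
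\[
 \tfrac12(A_{11}-A_{22})+\ii A_{12}=bZ^2,\qquad\phi=\tfrac12\tr A+sb .
\]

Put $h=\partial_Z^2(bZ^2)=\partial_s^2(s^2b)$. Integration by parts in $\varrho$ verifies that
\[
 \tfrac14\Delta_{y_\perp}(sb)=s^2b_{ss}+3sb_s+b=h-\int_0^1\varrho\,h(\sqrt\varrho\,y_\perp,y_3)\,\dd\varrho .
\]
The dilation has norm at most $C\varrho^{-1/2}$ on $H^2$. Also $|\partial_3^j(sb)|=|\partial_3^j(bZ^2)|$ for all $j$. Using $\nabla^2V\in L^1+L^2$, we conclude that
\begin{equation}\label{eq:phi}
 \|\nabla^2\phi\|_{H^2}\lesssim\|\nabla^2A\|_{H^2}\lesssim\|v^*v\|_{H^2\cap W^{2,1}} .
\end{equation}

Solve
\[
 \partial_t\Phi+\frac{|\nabla\Phi|^2}{2t^2}+\epsilon t^{-\theta}\phi=0,\qquad\Phi(1)=0,
\]
by characteristics. This is possible during the lifespan of $v$ as long as $\nabla^2\Phi$ stays bounded. The functions $w=\ee^{-\ii\Phi}v$ and $H=\nabla^2\Phi$ satisfy
\[
\begin{aligned}
 \partial_tw+t^{-2}\bigl(\nabla\Phi\cdot\nabla w+\tfrac12(\tr H)w\bigr)&=\tfrac\ii2t^{-2}\Delta w,\\
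 \partial_tH+t^{-2}\bigl(\nabla\Phi\cdot\nabla H+H^2\bigr)&=-\epsilon t^{-\theta}\nabla^2\phi .
\end{aligned}
\]
Since $v^*v=w^*w$, the $H^2$ energy estimates and \eqref{eq:phi} give
\[
\begin{aligned}
 \frac{\dd}{\dd t}\|w\|_{H^2}&\lesssim t^{-2}\|H\|_{H^2}\|w\|_{H^2},\\
 \frac{\dd}{\dd t}\|H\|_{H^2}&\lesssim t^{-2}\|H\|_{H^2}^2+\epsilon t^{-\theta}\|w\|_{H^2}^2 .
\end{aligned}
\]
As $t^{-1-\theta}$ is integrable, a continuity argument yields $\|H\|_{H^2}\lesssim\epsilon t^{1-\theta}$ and $\|w\|_{H^2}\le2$ for small $\epsilon$. Thus $\|v\|_\infty=\|w\|_\infty\lesssim1$. Lemma~\ref{lem:LWP} and \eqref{eq:rho} complete the proof.
\end{proof}

\end{document}
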